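# Nonpositively curved homology spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the following: "In every dimension $n\not\equiv 2 \pmod 4$, some closed manifold of nonpositive sectional curvature has the integral homology of $S^n$." The other dimensions are exactly those excluded by Hopf's sign conjecture. In odd dimensions the sphere can be replaced by any closed manifold with vanishing rational Pontryagin classes.

## I. Introduction

A curvature condition may restrict the homotopy groups of a closed manifold, or its homology. Negative Ricci curvature restricts neither in dimensions $\ge3$, by Lohkamp's theorem [L]. Nonpositive sectional curvature makes the manifold aspherical, but its effect on homology is far less clear. The main expected restriction is Hopf's conjecture that $(-1)^m\chi\ge0$ in dimension $2m$.

The test question is whether a closed aspherical manifold can be an integral homology sphere. Dimension three has many examples. In dimension four this was Problem 4.17 of Kirby's list [Ki].

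Rational homology spheres came first. Szczepański [Sz] found flat ones in odd dimensions, and Luo [Lu] found an aspherical one in dimension four. Ratcliffe and Tschantz [RT] then solved Kirby's problem by Dehn filling the cusps of a particular hyperbolic 4-manifold. To my knowledge no aspherical integral homology sphere was known in any dimension $\ge5$.

There are also general existence theorems. Kan and Thurston [KT] realized the homology of any connected space by an aspherical complex, and Leary [Le] by a nonpositively curved cube complex. These complexes are not manifolds. Hyperbolization [G, DJ, O, BRR] does produce manifolds, but the resulting map is in general only surjective on homology. In dimension three the homology can be preserved by using Thurston's theory [My].

We instead combine local models with a covering, in loose analogy with the scheme by which Lohkamp made negative Ricci curvature independent of hyperbolic Dehn surgery. He builds a local model by induction on the dimension, placing circle-invariant pieces in tubular neighborhoods, and then distributes small copies of it by a covering argument. His model preserves the topology. Ours will preserve the homology.

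## II. New results

**Theorem 1.** *For every positive $n\not\equiv2\pmod4$ there is a closed Riemannian $n$-manifold with $\sec\le0$ and the integral homology of $S^n$.*

An example of dimension $4k+2$ would have $\chi=2$ and disprove Hopf's conjecture. The spheres of Theorem 1 are the doubles and the boundaries of the following homology balls.

**Theorem 2.** *For every positive $n\equiv0,1\pmod4$ there is a compact acyclic $n$-manifold with $\sec\le0$ and smooth boundary, whose metric is a product near the boundary.*

In odd dimensions we obtain a Kan–Thurston theorem for closed manifolds.

**Theorem 3.** *Let $M$ be a closed connected smooth manifold of odd dimension whose rational Pontryagin classes vanish. Then there are a closed Riemannian manifold $N$ of the same dimension with $\sec\le0$, and a map $N\to M$ that induces an isomorphism on homology for every local coefficient system on $M$.*

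This applies to all odd-dimensional rational homology spheres and stably parallelizable manifolds, and to all simply connected 5-manifolds.

The last result is the tool behind the others, and it needs some terminology. Manifolds are compact and may have corners. All metrics are products near each face, so gluing along isometric faces gives smooth metrics. A *cap* is a 2-disc with smooth boundary and such a metric.

A *tube system* in $W$ is a finite family of isometrically embedded products $T_j=Z_j\times D_j$ of codimension zero, with caps $D_j$, such that:

- the metric is a product on both sides of $Z_j\times\partial D_j$;
- any $k$ tubes meet in a product $Z'\times D_{j_1}\times\dots\times D_{j_k}$;
- $\sec\le0$ outside the tubes.

Faces, and all hypersurfaces along which we cut, must meet $T_j$ in products with $D_j$. Each $Z_j$ inherits a tube system from the other tubes.

A *round block* is a connected manifold isometric to $V\times I$, with $I$ an interval, or to $(V\times S^1)/\mathbb Z_r$. Here $\mathbb Z_r$ acts isometrically on $V$ and freely by rotations on $S^1$. The tubes of the block must come from invariant tubes of $V$, with trivial action on the caps.

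A *decomposition of height $0$* writes $W$ as a disjoint union of round blocks. A decomposition of height $\le h$ writes $W=W_1\cup_HW_2$, where $H$ is a union of disjoint faces of each $W_i$, and decomposes both $W_i$ with height $<h$.

**Theorem 4.** *Let $W$ be a closed manifold with a tube system and a decomposition into round blocks. Then there are a closed manifold $N$ of the same dimension with $\sec\le0$, and a map $N\to W$ that induces an isomorphism on homology for every local system that is trivial on each block.*

*Remark.* Theorem 3 fails in even dimensions, as $S^2$ shows. I do not know whether its hypothesis on Pontryagin classes can be dropped. The proof needs it, because it puts on $M$ a metric that is piecewise a product of surfaces and intervals.

## III. The proofs

The argument has two main parts.

1. Two three-dimensional models replace a tube by a nonpositively curved piece with the same homology. This gives Theorem 4 and, by induction on the dimension, Theorems 1 and 2 (§§1–3).
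2. A covering argument produces a tube system and a decomposition on every manifold of Theorem 3 (§§4–6).

### 1. The local models

Let $P_m$, $m\ge3$, be the right-angled $m$-gon made of $m$ unit squares around a common vertex. Near this center the metric is $dr^2+(mr/4)^2d\theta^2$ with $\theta\in\mathbb R/2\pi\mathbb Z$, and these polar coordinates define the smooth structure.

Replacing $mr/4$ by a suitable convex function near the center smooths $P_m$ with $\sec\le0$ if $m\ge4$. For $m=3$ we let the convex function become constant and close up with a cap, so that $\sec\le0$ outside the cap. We call these smooth surfaces, and their rescalings, *standard polygons*.

In the same way a hyperbolic metric with geodesic boundary can be made a product near the boundary, keeping $\sec\le0$, the boundary lengths and the symmetries. In particular there are nonpositively curved pairs of pants with any boundary lengths.

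The first model is a substitute for a solid torus.

**Lemma 1.** *Let $D$ be a cap, and let $\mathbb Z_r$ act freely by rotations on a circle $S^1$ of any length. There is a 3-manifold $E$ with $\sec\le0$ and boundary $S^1\times\partial D$ with the following properties.*

*(i) The action extends freely and isometrically to $E$. The identity of the boundary extends to an equivariant homology equivalence $E\to S^1\times D$.*

*(ii) Two invariant separating tori cut $E$ into three pieces. Each piece has an invariant parallel unit field, tangent to its boundary, whose flow is periodic and whose dual form has commensurable periods.*

*Proof.* Let $S^1$ have length $r\lambda$. Choose coprime $p,q\ge2$, both prime to $r$. Let $F$ be the Milnor fiber of $x^p+y^q$, with its monodromy $\varphi$ of order $pq$. It has one boundary circle, and the characteristic polynomial of $\varphi$ on $H_1(F)$ is [Mi]
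$$\frac{(t^{pq}-1)(t-1)}{(t^p-1)(t^q-1)} .$$
This takes the value $1$ at $t=1$, and $\varphi^r$ has the same characteristic polynomial. So $\varphi^r-1$ is invertible on $H_1(F;\mathbb Z)$.

Give $F$ an invariant metric with $\sec\le0$ and boundary length $\lambda$. Then $\varphi$ rotates $\partial F$ by $\rho\lambda$ for a rational $\rho\in[0,1)$. Put $\tau=\lambda\sqrt{1-\rho^2}$ and
$$E_0=(F\times\mathbb R)\big/\big((x,t)\sim(\varphi x,t+\tau)\big).$$
The boundary of $E_0$ is a flat torus with basis $\ell=(\lambda,0)$, $m=(\rho\lambda,\tau)$. Thus $|\ell|=|m|=\lambda$ and $\langle\ell,m\rangle=\rho\lambda^2$.

Let $P$ be a nonpositively curved pair of pants with outer boundary $\partial D$ and two inner circles of length $\tau$. Choose a closed 1-form $\alpha$ on $P$ that vanishes near $\partial D$, is parallel near the inner circles, and has periods $\pm\rho\lambda$ on them. Give $P\times\mathbb R/\lambda\mathbb Z$ the metric $g_P+(dt+\alpha)^2$, which is locally a product.

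Each inner boundary torus is isometric to $\partial E_0$, with the $t$-circle corresponding to $m$ and the circle of $\partial P$ to $\pm\ell$. Glue in two copies of $E_0$. The result fibers over the circle with fiber $F\cup P\cup F$. The monodromy acts on the first homology $H_1(F)\oplus H_1(F)$ by $\varphi^{\pm1}$ on each summand.

Map this manifold to $\mathbb R/\lambda\mathbb Z\times D$ by the fibration and by any extension of the boundary projection to $D$. Let $E$ be the induced $r$-fold cyclic cover. The Wang sequence gives (i), and the fields $\partial_t$ on the three pieces give (ii). ∎

A connected manifold with a field as in (ii) is a round block. Indeed, the dual form defines a fibration over a circle, and the return map of the flow is an isometry of finite order.

The second model is a clasp.

**Lemma 2.** *Let $D$ be a cap and let $\varepsilon>0$ be small. There are two disjoint arcs in $D\times[0,\varepsilon]$, one with both ends on the bottom and one with both ends on the top, whose exterior $Q$ has a metric with $\sec\le0$ such that:*

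*(i) the side $\partial D\times[0,\varepsilon]$ has its product metric, and the annuli around the arcs are flat;*

*(ii) $Q$ decomposes into products of a surface and an interval.*

*Proof.* Take the Borromean rings in $\mathbb R^3\cup\{\infty\}$, formed by the ellipse $\{z=0,\ x^2+y^2/4=1\}$ and its cyclic permutations. The axes and the rings divide the boundary of a closed octant into six quadrilaterals. This makes the octant a combinatorial cube, in which the rings form three disjoint edges.

Give it the metric of a Euclidean cube whose edge length is a quarter of the length of $\partial D$. Each of the three edges $e$ has a neighborhood $e\times[0,\varepsilon]^2$. Replace the square by a standard pentagon of side $\varepsilon$, attached along the two inner sides of the square. Of the three free sides, two prolong faces of the cube, and the middle one gives a new flat face. We obtain a metric with $\sec\le0$ on the octant minus a neighborhood of the rings.

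Let $Q$ be the union of the four reflected copies in $\{z\ge0\}$. This half-space is a ball $D\times[0,\varepsilon]$ whose side runs along the ring in $z=0$. One of the other rings meets that plane twice inside the ellipse, and the other meets it twice outside. This gives the two arcs, and (i).

For (ii), cut along $x=0$, then along $y=0$, and then along the planes at distance $\varepsilon$ from the faces of each cube. ∎

### 2. Replacing a tube

Decompositions pass to products with any manifold, to the cores $Z_j$, and to the exterior of a tube. They survive adding or removing a thin collar along disjoint faces.

They also pass, with the same height, to the double along a union $H$ of disjoint faces. To see this, double each cut, which reduces the claim to a single block. In $V\times I$ the set $H$ consists either of ends or of sides, so the double is again a product with an interval or a circle. In $(V\times S^1)/\mathbb Z_r$ we double $V$ equivariantly. In all cases the new blocks fold onto old ones.

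**Proposition 3.** *Let $Z$ be closed, with a tube system and a decomposition, and let $D$ be a cap. There is a decomposed manifold $Y$ with boundary $Z\times\partial D$, whose tube system consists only of prolongations of the tubes of $Z$. There is a map $Y\to Z\times D$, equal to the identity on the boundary, with this property: for every local system on $Z$ that is trivial on the blocks, the map is a homology isomorphism, and the pulled-back system is trivial on the blocks of $Y$.*

In particular, if $Z$ has no tubes then $Y$ has $\sec\le0$.

*Proof.* We use induction on the height. In height $0$ we may assume $Z=(V\times S^1)/\mathbb Z_r$. Put
$$Y=(V\times E)/\mathbb Z_r ,$$
with $E$ from Lemma 1. The map $V\times E\to V\times S^1\times D$ is an equivariant homology equivalence of free $\mathbb Z_r$-spaces. By the spectral sequence of a covering, it induces a homology equivalence of the quotients. Lemma 1(ii) cuts $Y$ into round blocks.

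For the inductive step, remove thin collars and write
$$Z=Z_1\cup(H\times[0,\varepsilon])\cup Z_2,$$
where the $Z_i$ have smaller height. Let $L_1,L_2$ be the bottom and top of $Q$, each a disc with two holes. Put
$$Y_0=(Z_1\times L_1)\cup(H\times Q)\cup(Z_2\times L_2).$$
This manifold has $\sec\le0$ outside the prolonged tubes of $Z$.

The boundary of $Y_0$ consists of $Z\times\partial D$ and two further parts. The $i$-th part is made of two copies of $Z_i\times S^1$, joined by the product of $H$ with a flat annulus. So it is isometric to $\widehat Z_i\times\partial D_i$, where $D_i$ is a cap and $\widehat Z_i$ is the double of $Z_i$ with a collar inserted.

Gluing in both $\widehat Z_i\times D_i$ refills the arcs and recovers $Z\times D$ topologically. The projection $\widehat Z_i\to Z$ is homotopic to the folding map. Hence our local systems are trivial on the blocks of $\widehat Z_i$.

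The $\widehat Z_i$ have smaller height than $Z$, so induction provides substitutes $Y_i$ for $\widehat Z_i\times D_i$. Put $Y=Y_0\cup Y_1\cup Y_2$. By Mayer–Vietoris, $Y\to Z\times D$ is a homology isomorphism.

To decompose $Y$, cut off $Y_1$ and $Y_2$, and then the two pieces $Z_i\times L_i$. These four are already decomposed. In $H\times Q$, cut $Q$ as in Lemma 2(ii), and cut $H$ along the traces of the cuts of $Z_1$. The resulting pieces are products with an interval, and they lie over blocks of $Z$. ∎

*Proof of Theorem 4.* Replace $T_1=Z_1\times D_1$ by the manifold $Y$ of Proposition 3. The result is decomposed and has one tube fewer. It maps to $W$ by a homology isomorphism, and the local systems remain trivial on its blocks. Repeat until no tube is left. ∎

### 3. Induction on the dimension

*Proof of Theorem 2.* In dimension one take an interval.

In dimension four take two nonpositively curved pairs of pants $P,P'$, with boundary circles $a_0,a_1,a_2$ and $b_0,b_1,b_2$. The product $P\times P'$ has nine corner tori $a_i\times b_j$, each with a neighborhood $a_i\times b_j\times[0,\varepsilon]^2$.

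At the four corners with $i,j\in\{1,2\}$, replace the square by a standard pentagon as in Lemma 2. This creates a new face $a_i\times b_j\times I$. Attach to it a product $E_{ij}\times I$, where $E_{ij}$ comes from Lemma 1 with $r=1$. For $ij=11,12,21,22$ choose the circle that bounds in $E_{ij}$ to be $a_1,b_2,b_1,a_2$ respectively.

Each attached piece has relative homology $\mathbb Z$ in degrees $2$ and $3$. The boundaries of the generators are $a_1,a_2,b_1,b_2$, which form a basis of $H_1(P\times P')$, and the four tori $a_i\times b_j$, which form a basis of $H_2(P\times P')$. So the result is acyclic.

At the other five corners, replace the square by a standard triangle attached along its two inner sides. The third side joins the adjacent faces smoothly. This removes the corner and creates a tube $T^2\times D$, which we replace by Proposition 3.

We obtain an acyclic 4-manifold $X$ with $\sec\le0$. Its boundary is made of pieces $S^1\times P$, $S^1\times P'$, $T^2\times I$ and $E_{ij}$, glued along tori. These tori separate, since $\partial X$ is a homology sphere. Hence $\partial X$ decomposes into round blocks.

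Now let $A$ satisfy the theorem in dimension $n$. The product $A\times X$ is acyclic, has $\sec\le0$, and has a corner along $Z=\partial A\times\partial X$. Remove the corner with a standard triangle as before. The core $Z$ of the resulting tube has $\sec\le0$, and it decomposes because $\partial X$ does. Proposition 3 now gives the theorem in dimension $n+4$. ∎

*Proof of Theorem 1.* The doubles of these manifolds are homology spheres of dimensions $\equiv0,1\pmod 4$. The boundaries of those of dimension $4k$ are totally geodesic homology spheres of dimension $4k-1$. ∎

### 4. Tilings

A *polygon* is a disc with at least three corners. A *brick* is a Riemannian product of polygons and intervals, called its *factors*. A *tiling* of a closed Riemannian manifold is a finite regular cell decomposition into bricks, in which each face of a cell inherits its factors from that cell.

All angles are right. So near an interior point of a cell $c$ of codimension $k$, the tiling is that of $c\times\mathbb R^k$ by orthants. The facets therefore continue straight and form immersed hypersurfaces with product collars, the *sheets*.

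A *domain* is a union of top cells with smooth boundary. It is *simple* if its sheets, continued only inside the domain, are embedded and two-sided. A tiling is *tame* if:

- **(a)** the interiors of simple domains cover the manifold;
- **(b)** every triangular factor $\Delta$ extends to an embedded product $Z\times\Delta$ of codimension zero, tiled as a product, with $Z$ closed.

A product of subdivided circles is tame.

A *refinement* is a subdivision, possibly with a new metric, that is again a tiling, keeps simple domains simple, and preserves (b). The basic example adds the parallels at a small distance on both sides of all sheets. The flat rectangles so created count as products of two intervals.

**Lemma 4.** *Let $\Omega_1$ be a domain, and let $\Omega_2$ be a union of top cells whose boundary has corners only in the interior of $\Omega_1$. Let $t_i$ be the outward signed distance from $\partial\Omega_i$, and let $\eta>0$. Some refinement has a domain $\Omega$, bounded by new sheets, that contains $\Omega_1\cup\Omega_2$ in its interior and lies within $\eta$ of it. Near $\partial\Omega$ its signed distance $t$ satisfies*
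$$dt=c_1\,dt_1+c_2\,dt_2,\qquad c_1,c_2\ge0,$$
*where $c_i=0$ farther than $\eta$ from $\partial\Omega_i$. The distance to an old sheet is unchanged near that sheet.*

We call $\Omega$ a *rounded union*.

*Proof.* Enlarge $\Omega_1$ by a thin collar. The two boundaries then have no common facet, and they cross orthogonally along a closed submanifold $Z$. Add the parallels at a small distance $2\delta$. The region $0\le t_1,t_2\le2\delta$ becomes a tiled product $Z\times[0,2\delta]^2$.

In the square choose a convex arc $\gamma$ from $(\delta,2\delta)$ to $(2\delta,\delta)$ that rounds the corner of the quadrant $\{t_1,t_2\ge\delta\}$ and is straight near its ends. Let $t$ be the Euclidean signed distance from $\gamma$, increasing into the quadrant. Let $s$ be the arclength of the nearest point on $\gamma$. Change the metric on a compact subset of the open square so that it equals $ds^2+dt^2$ near $\gamma$. Then $\gamma$ cuts the square into a triangle and a pentagon, which become new factors.

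Continue $Z\times\gamma$ by $\{t_1=\delta\}$ outside the $2\delta$-neighborhood of $\Omega_2$, and by $\{t_2=\delta\}$ outside that of $\Omega_1$. There it simply bisects an interval factor. This embedded hypersurface bounds $\Omega$, and $dt$ has the stated form. Every other sheet or triangle that meets the modified region meets it in a product with the square. So we have a refinement, and the last assertion holds. ∎

### 5. The covering argument

We first introduce coordinates. Identify every interval factor with $[-1,1]$, symmetrically, and isometrically near the ends. Identify every $m$-gon factor with $P_m$ by a diffeomorphism that, near each edge, is the product of the identification of that edge with the identity. Make one choice for each isometry type, carrying isometries to isometries. This is possible because finite group actions on a disc are linear.

These identifications give the tiled manifold $W$ a flat metric with cone singularities. For each cell $c$ of codimension $k$ there is a smooth isometric chart
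$$\operatorname{int}c\times(-1,1)^k\hookrightarrow W,$$
with coordinates $x_1,\dots,x_k$ on the second factor. Each point of $W$ lies in exactly one of the open cubes $\{\text{center of }c\}\times(-1,1)^k$. We call the corresponding chart *its* chart.

We may add finitely many *levels*, that is, the parallels to all sheets at distances in $(0,1)$. Smoothing the cone points in small discs then gives a refinement.

A *box* is a set
$$R=c(\sigma)\times\prod_i[\alpha_i,\beta_i]$$
that lies in the interior of a simple domain. Here $c(\sigma)$ is $c$ shrunk about its center by a factor $\sigma\in(0,1)$, and the numbers $|\alpha_i|,|\beta_i|$ are distinct and lie in $(0,1-\sigma)$. The facets of $R$ lie in levels. We extend their outward conormals to nearby points as differentials of the level functions.

**Lemma 5.** *Let the interiors of finitely many boxes cover a compact set $C$, and let $\eta>0$. Some refinement has a domain $\Omega$, bounded by new sheets, that contains $C$ in its interior and lies within $\eta$ of the boxes. At each point of $\partial\Omega$ its outward conormal is a nonnegative combination of the outward conormals of box facets that pass within $\eta$.*

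*Proof.* Add the levels of all the facets. Consider one box $R$, inside a simple domain $\Omega_0$.

A sheet of $\Omega_0$ through a facet of $R$ misses the interior of $R$. For the level $1-\sigma$ this is clear. For a facet $x_i=\alpha_i$, the other hypersurfaces of the same level that can meet $R$ are $x_j=\pm\alpha_i$ with $j\ne i$, and $x_i=-\alpha_i$. The former cross the facet, and the latter lies on the other side of $x_i=0$. Since $\Omega_0$ is simple, they belong to other sheets. The same holds for $\beta_i$.

Start with the complement of $\Omega_0$, enlarged by a thin collar. Form successive rounded unions with thin slabs around the sheets through the facets of $R$. The part of the complementary domain that lies in $R$ is itself a domain. It contains any prescribed compact subset of $\operatorname{int}R$, and its conormals have the required form by Lemma 4.

Do this for each box, and take successive rounded unions of the results. At each step choose the scale so small that the conormal formulas obtained earlier hold throughout the collars used. ∎

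**Proposition 6.** *Let $W$ be tamely tiled, and let $M\subset W$ be a closed connected framed submanifold of codimension $k\ge1$. After a refinement and an isotopy, $M$ is a component of an orthogonal intersection of $k$ domain boundaries, framed by their normals. In particular $M$ has a tame tiling.*

*Proof.* Let $S$ be $W$, or a union of components of an orthogonal intersection of domain boundaries. Let $A\subset S$ be a compact smooth submanifold of codimension zero. We claim:

$(*)$ Some refinement has a domain $\Omega$, bounded by new sheets, such that $\Omega\cap S$ is isotopic to $A$ in $S$.

Write $A=\{f\le0\}$ with $0$ a regular value. By Sard's theorem we may assume that $0$ is also a regular value of $f$ on the intersection of $S$ with each of the open cubes above. For $p\in\partial A$, let $J(p)$ be the set of fields $v=\pm\partial/\partial x_i$ of its chart that are tangent to $S$ and satisfy $vf(p)>0$. This set is not empty.

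Patch such fields by a partition of unity, using each only where it increases $f$. We get a field $\xi$ on $S$ with $\xi f>0$ on some band $\{|f|\le\mu\}$. If $p$ lies in the chart of $p'$, then the coordinates $x_i$ of $p'$ are among those of $p$. So near each $p\in\partial A$, the field $\xi$ is a nonnegative combination of the fields in $J(p)$.

Around each $p\in\partial A$ choose a box whose trace on $S$ lies in this neighborhood and in $\{|f|<\mu\}$. Place the *entry facets*, through which the fields of $J(p)$ enter, at distance about $\varrho$ from $p$. Place all other facets at distance about $\varrho^2$. For small $\varrho$, the entry facets meet $S$ only in $\{f<0\}$. On the other facets the outward conormal is nonnegative on $\xi$.

Around each interior point of $A$ choose a box that meets $S$ only in $\{f<0\}$. Apply Lemma 5 to a finite subcover of $A$, with $\eta$ small. Then $\Omega\cap S$ lies in $\{f<\mu\}$, and its boundary lies in $\{f>0\}$. Along this boundary neither entry facets nor interior boxes contribute to the conormal. Hence $\xi$ points weakly outward there.

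The new sheets are orthogonal to $S$, so a small perturbation of $\xi$ points strictly outward and still increases $f$. Each of its trajectories through the band crosses $\partial\Omega$ exactly once. This proves $(*)$.

Apply $(*)$ first to a tubular neighborhood $M\times D^k\subset W$. Apply it next to the product of $M$ with a hemisphere in the resulting boundary $M\times S^{k-1}$, and continue. After $k$ steps we reach $M\times S^0$. Simple domains and the products in (b) restrict to this intersection, so its tiling is tame. ∎

A stably parallelizable manifold embeds in a torus with trivial normal bundle, so it has a tame tiling. For the general case we need more ambient manifolds.

### 6. The ambient manifolds

We use three published results. Here $G$ is a finite group.

- **[S]** $RO(G)$ is additively generated by representations induced from real representations of subgroups of dimension at most two.
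- **[AS]** $KO(BG)$ is the completion of $RO(G)$ at the augmentation ideal. So the restriction of any class to a finite connected subcomplex comes from a virtual representation.
- **[F, FP]** Let $q$ be an odd prime power and $\Gamma=\bigcup_rO_r(\mathbb F_q)$. The plus construction $B\Gamma^+$ is homotopy equivalent to the homotopy fiber of $\psi^q-1\colon BO\to BSO$.

We write $[TW]$ for the reduced class of the tangent bundle.

**Lemma 7.** *Let $K$ be a finite connected complex. Let $\zeta\in\widetilde{KO}(K)$ come from a homomorphism $\pi_1K\to G$ and a virtual representation of $G$. Then there are tamely tiled manifolds $W$ of arbitrarily large dimension and maps $\iota\colon K\to W$ with $\iota^*[TW]=\zeta$.*

*Proof.* Reduced classes that come from representations of $G$ have finite order. By [S], $\zeta$ therefore comes from a sum, with positive coefficients, of representations $\operatorname{Ind}_H^GU$ with $\dim U\le2$.

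Let $H$ act on $[-1,1]$, or on a standard $m$-gon with $m\ge4$, with representation $U$ at the center. Glue $2^2$, respectively $2^m$, copies by independent reflections in the faces. This gives a tiled circle or closed surface $F_U$ with an action of $H$.

Let $F$ be the product of the coinduced spaces $\operatorname{Map}_H(G,F_U)$. Its product tiling is $G$-invariant, has no triangles, and has embedded two-sided sheets. There is a fixed point whose tangent space is the chosen sum of representations.

Let $B$ be the boundary of a smooth regular neighborhood of $K$ in a torus of large dimension. It is stably parallelizable, and the projection $B\to K$ has a homotopy section. By Proposition 6, $B$ is tamely tiled. Let $\widetilde B\to B$ be the induced $G$-covering. By rounding small boxes as in Lemma 5, cover $B$ with the interiors of simple domains over which this covering is trivial.

Then $W=\widetilde B\times_GF$ is tamely tiled. The fixed point gives a section $B\to W$, and hence $\iota$. ∎

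**Lemma 8.** *If $W$ has a tame tiling and $\dim W\ge4$, then so has the result of surgery on any framed circle $C\subset W$.*

*Proof.* First replace every sheet by two close parallels. The tiling stays tame, and every generic loop now crosses an even number of facets. Our refinements add only pairs of parallels and boundaries of domains, so they preserve this parity.

By Proposition 6 we may assume that $C$ is a component of an intersection $t_1=\dots=t_k=0$ of domain boundaries, with the given framing. Take the rounded union of thin slabs around the parallels $t_i=\pm\delta$. Near $C$ all these operations are products with $C$. So the complementary component containing $C$ is a tiled product $C\times D^k$.

By Lemma 4, $\Sigma=\partial D^k$ is transverse to the radial field, so $D^k$ is a standard ball. The tiling of $\Sigma$ satisfies (b), and its sheets are embedded and two-sided.

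The circle $C$ has $2r\ge4$ vertices. Extend its subdivision to a tiling of a disc $D^2$ by $r-1$ parallel chords and one chord crossing them. Replace $C\times D^k$ by $D^2\times\Sigma$. This tiles the surgered manifold, and (b) still holds.

For (a), note that $D^2\times\Sigma$ together with a thin collar is a simple domain. Given an old simple domain $\Omega_0$, form the rounded union of $D^2\times\Sigma$ with half that collar and the closure of $W\setminus(\Omega_0\cup C\times D^k)$. Its complement is a domain inside $\Omega_0$, hence simple. If the roundings are small, the interiors of these simple domains cover the new manifold. ∎

**Proposition 9.** *Every closed connected manifold $M$ with vanishing rational Pontryagin classes has a tame tiling.*

*Proof.* By the Pontryagin character, $[TM]$ lies in the finite torsion subgroup of $\widetilde{KO}(M)$. Choose an odd prime $p$ not dividing the order of this subgroup. The operation $\psi^p$ is invertible on $\widetilde{KO}(M)[1/p]$, since this holds for spheres. So some power $\psi^q$, $q=p^j$, fixes $[TM]$. By [F, FP], the classifying map of $[TM]$ factors through $B\Gamma^+$.

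Let $B'\subset B\Gamma^+$ consist of $B\Gamma$ and only the 2-cells of the plus construction. The inclusion
$$B'\to B'\cup_{B\Gamma}B\Gamma^+$$
is acyclic and is an isomorphism on $\pi_1$, so it is a homotopy equivalence. Its target retracts onto $B\Gamma^+$. Hence $B'\to B\Gamma^+$ has a homotopy section, and the classifying map factors through $B'$.

By compactness, $[TM]$ is then pulled back from a class $\zeta$ on a finite complex $L=K\cup(\text{2-cells})$. Here $K$ is a connected subcomplex of $BG$ for a finite group $G\subset\Gamma$, and $\zeta|_K$ extends over $BG$. By [AS] and Lemma 7 there are a tamely tiled $W$ of large dimension and a map $\iota\colon K\to W$ with $\iota^*[TW]=\zeta|_K$. Fix a stable isomorphism that realizes this equality.

Represent the attaching loops of the 2-cells by disjoint circles in $W$. Each cell stably trivializes $TW$ along its circle. Attach 2-handles to $W\times I$ along these circles, with the framings for which the trivializations extend. Then $L$ maps to the resulting cobordism, and the tangent bundle pulls back to $\zeta$.

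The new end $W'$ of the cobordism is tamely tiled by Lemma 8. The cobordism arises from $W'$ by attaching cells of dimension $\dim W-1$. So the map from $M$ deforms into $W'$, and there to an embedding. Its normal bundle is stably trivial and of large rank, hence trivial. Proposition 6 applies. ∎

*Proof of Theorem 3.* Take a tame tiling of $M$, and use the identifications of §5 to make all its polygons standard. Then $\sec\le0$ outside the caps of the triangular factors. By (b), these caps form a tube system.

Cut $M$ successively along the boundaries of finitely many simple domains that cover it. Each piece lies in a simple domain. Cut it along each of its sheets together with one close parallel, so that every cut separates.

The final pieces are bricks. A brick of odd dimension has an interval factor, so it is a round block. It is also contractible, so every local system is trivial on it. Theorem 4 completes the proof. ∎

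## Acknowledgment

Several known ideas are used here. The height $0$ case of Proposition 3 is a form of knot surgery [FS], with metrics of the kind studied by Leeb [Lb]. Its inductive step is a metric version of Bing doubling, as applied to codimension two submanifolds by Daverman and Edwards [DE]. The cubical structure on the Borromean rings is Thurston's [T]. Tilings of the kind in §4 exist in dimension three by Cooper and Thurston [CT]. The insertion of pentagons is related to the blow-ups of [DJS].
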